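\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\sub}{\mathrm{Sub}}
\newcommand{\stab}{\mathrm{Stab}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Tor}{\mathrm{Tor}_1^R}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\p}{\mathfrak p}

\begin{document}

\title[Invariant Random Subgroups of Stable Groups]{On Invariant Random Subgroups of Stable Linear and Unitary Groups}
\author{Claude}
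\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a counterpart of Bass's normal subgroup theorem for invariant random subgroups of the stable linear group $\GL(R)$ of an arbitrary countable ring. An ergodic invariant random subgroup lies between the stabilizer of a Haar-random point of an algebraic action and the commutator subgroup of that stabilizer. For von Neumann regular rings this gives a complete list. We also classify the ergodic invariant random subgroups of $\mathrm O(\infty)$, $\mathrm U(\infty)$ and $\mathrm{Sp}(\infty)$, a problem raised by Atar and Levit, and those of all infinite-dimensional direct limits of compact simple Lie groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable group. Its subgroups form a compact subset $\sub(G)$ of $\{0,1\}^G$. A conjugation-invariant Borel probability measure on $\sub(G)$ is an {\it invariant random subgroup (IRS)} \cite{AGV,Ve}, and an extreme point of the set of IRSs is called {\it ergodic}. Normal subgroups give the Dirac IRSs. Stabilizers of random points in measure-preserving actions give further examples.

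The IRSs of many direct limits of permutation groups are known. Vershik \cite{Ve} treated the finitary symmetric group, Thomas and Tucker-Drob \cite{TT} the limits of alternating groups, and Dudko and Medynets \cite{DM} the simple block-diagonal limits with finitely many ergodic measures. Zheng \cite{Zh} extended the last result to topological full groups of minimal $\Z^d$-actions.

Much less is known for limits of matrix groups. Atar and Levit \cite{AL} recently proved a conjecture of Thomas by classifying the IRSs of $\mathrm{SL}_\infty(\mathbb F_q)$ and $\GL_\infty(\mathbb F_q)$. Their proof uses Skudlarek's list of characters \cite{Sk} and Vershik's theorem. In \cite[Section 1.3]{AL} they propose the classification for the infinite-dimensional unitary, orthogonal and symplectic Lie groups. In another direction, Bass \cite{Ba} described the normal subgroups of $\GL(R)=\bigcup_n\GL_n(R)$ for every ring $R$: they are the subgroups $H$ with $E(R,I)\le H\le\GL(R,I)$ for an ideal $I$. We know of no earlier version of this theorem for IRSs over general rings. The present paper solves both problems.

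Let $R$ be a countable ring with identity. A {\it compact module} is a compact metrizable abelian group on which $R$ acts by continuous endomorphisms. For a compact right module $N$ and a compact left module $M$, consider the ideals
$$I_N=\{x\in R: Nx\text{ is finite}\},\qquad I_M=\{x\in R: xM\text{ is finite}\}.$$
The group $\GL(R)$ acts on pairs formed by a row $w\in N^\N$ and a column $v\in M^\N$ by $y(w,v)=(wy^{-1},yv)$. Haar measure is invariant, and it is ergodic by the Hewitt--Savage law. Write $\langle w\rangle\le N$ and $\langle v\rangle\le M$ for the submodules generated algebraically by the coordinates. The {\it level} of $H\le \GL(R)$ is the ideal generated by the entries of the matrices $h-1$, $h\in H$. It is almost surely constant for an ergodic IRS.

\begin{theorem}\label{ThMain}
Let $\varphi$ be an ergodic IRS of $\GL(R)$, of level $I$. There are compact modules $N,M$ with $I_N=I_M=I$, and an ergodic invariant measure on $\sub(\GL(R))\times (N^\N\times M^\N)$ with marginals $\varphi$ and Haar measure, such that the following holds for almost every $(H,w,v)$.

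(1) The stabilizer $S=\stab(w,v)$ satisfies $[S,S]\le H\le S$.

(2) More precisely, $H$ contains the kernel of the canonical homomorphism
$$\theta:S\to\Tor(\langle w\rangle,\langle v\rangle)\oplus\GL(R,I)^{\mathrm{ab}}$$
defined in Section \ref{SecPrelim}.
\end{theorem}

Call two compact right modules {\it equivalent} if they give the same numbers $|N^nX|\in\N\cup\{\infty\}$ for all finite matrices $X$ over $R$, where $n$ is the number of rows of $X$. Equivalence of left modules is defined symmetrically.

\begin{theorem}\label{ThList}
(1) Let $R$ be von Neumann regular. The ergodic IRSs of $\GL(R)$ correspond bijectively to triples $(N,M,\Lambda)$, where $N,M$ are compact modules, taken up to equivalence, with $I_N=I_M=I$, and $\Lambda\le K_1(R,I)$. The IRS is the law of $\{g\in\stab(w,v):[g]\in\Lambda\}$.

(2) Let $R$ be arbitrary. The ergodic IRSs of level $R$ correspond bijectively to isomorphism classes of triples $(N,M,\Lambda)$, where $N,M$ are finite modules and $\Lambda\le\Tor(N,M)\oplus K_1(R)$. The IRS is the law of $\theta^{-1}(\Lambda)$.
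\end{theorem}

The case $R=\mathbb F_q$ is the theorem of Atar and Levit. For a general ring and a proper level, the subgroup $\theta(H)$ can carry additional randomness (Example \ref{Ex}), and we do not list its possible laws.

Now let $\K$ be $\mathbb R$, $\mathbb C$ or $\mathbb H$, and let $U=\bigcup_nU_n$ be $\mathrm O(\infty)$, $\mathrm U(\infty)$ or $\mathrm{Sp}(\infty)$, respectively. The determinant maps $U$ onto $Z=\{\pm1\}$, $\mathbb T$ or $\{1\}$. For limits of Lie groups, IRSs are measures on closed subgroups.

\begin{theorem}\label{ThLie}
(1) The ergodic IRSs of $U$ are $\delta_{\{1\}}$ and the laws $\varphi_{k,\Lambda}$ of
$$\{g\in U: gv_1=v_1,\ldots,gv_k=v_k,\ \det g\in\Lambda\}.$$
Here $k\ge0$, $\Lambda\le Z$ is closed, and $v_1,\ldots,v_k\in\K^\N$ have independent standard Gaussian coordinates. These IRSs are pairwise distinct.

(2) Let $G$ be a strictly increasing union of compact connected Lie groups with simple Lie algebras. Unless $G$ is isomorphic to $\mathrm{SO}(\infty)$, $\mathrm{Spin}(\infty)$, $\SU(\infty)$ or $\mathrm{Sp}(\infty)$, every ergodic IRS of $G$ is a Dirac measure.
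\end{theorem}

The IRSs of the four exceptional groups follow from (1); see Remark \ref{RemSpecial}. Part (2) applies to the block-diagonal limit $\SU(2^\infty)$, in contrast with the block-diagonal limits of symmetric groups.

The averaging step in Lemma \ref{LemAverage} is adapted from Dudko and Medynets \cite{DM}. They average a fixed-point function over a subgroup attached to a region of the space, and use the fact that infinite orbits contribute nothing to the limit. They deduce that a typical subgroup is normalized by a pointwise stabilizer, and identify the law on a family of events closed under intersections. We replace their regions by submodules and average over groups of transvections. No classification of characters is then needed. The resulting finite-index statement is a linear analogue of a step in Zheng's double commutator lemma \cite{Zh}. For Lie groups, Sard's theorem gives the corresponding statement about finite codimension.

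Section \ref{SecPrelim} fixes the notation. Section \ref{SecThick} shows that a typical subgroup contains many transvections and draws the algebraic consequences. The three theorems are proved in Section \ref{SecProof}.

\section{Preliminaries}\label{SecPrelim}

Let $V$ be the right module of finitely supported columns over $R$, with basis $(e_i)_{i\in\N}$, and let $V'$ be the left module of finitely supported rows, with basis $(e_i')$. The subscripts $\le n$ and $>n$ restrict the support. For $a\in V$ and $f\in V'$, the product $af$ is a finitely supported matrix and $fa\in R$. For submodules $C\le V$ and $D\le V'$, we write $CD$ for the additive span of the matrices $af$ with $a\in C$, $f\in D$.

The group $E(R)$ is generated by the matrices $e_{ij}(r)=1+e_ire_j'$, $i\ne j$. For an ideal $I$, the group $\GL(R,I)$ is the kernel of reduction modulo $I$, and $E(R,I)$ is the normal closure in $E(R)$ of the $e_{ij}(x)$, $x\in I$. By the Whitehead lemma \cite{Ba}, $E(R,I)=[\GL(R),\GL(R,I)]$. We denote by $[g]$ the class of $g$ in $K_1(R,I)=\GL(R,I)/E(R,I)$.

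The commutator subgroup of $\GL(R,I)$ is normal in $\GL(R)$, lies in $E(R,I)$, and contains $e_{ij}(xy)=[e_{ik}(x),e_{kj}(y)]$ for $x,y\in I$. Hence $\GL(R,I)^{\mathrm{ab}}=K_1(R,I)$ when $I=I^2$.

\begin{definition}
(1) For submodules $C\le V$ and $D\le V'$, set
$$G(C,D)=\{g\in\GL(R):(g-1)V\subset C,\ V'(g-1)\subset D\}.$$

(2) For $H\le\GL(R)$, set $C(H)=\sum_{h\in H}(h-1)V$ and $D(H)=\sum_{h\in H}V'(h-1)$.
\end{definition}

The set $G(C,D)$ is a group which preserves $C$ and $D$, and $H\le G(C(H),D(H))$. Replacing $H$ by $yHy^{-1}$ replaces $C(H)$ and $D(H)$ by $yC(H)$ and $D(H)y^{-1}$, and does not change the level.

Since $V$ and $V'$ are free, tensoring $0\to C\to V\to V/C\to0$ with $V'/D$ gives
$$\Tor(V/C,V'/D)=\ker\big(CV'/CD\to VV'/VD\big)=(CV'\cap VD)/CD.$$
For $g,g'\in G(C,D)$ we have $g-1\in CV'\cap VD$ and $(g-1)(g'-1)\in CD$. So, if the entries of the elements of $C$ generate the ideal $I$, then
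$$\theta(g)=\big(g-1+CD,\ g\,[\GL(R,I),\GL(R,I)]\big)$$
defines a homomorphism $\theta:G(C,D)\to\Tor(V/C,V'/D)\oplus\GL(R,I)^{\mathrm{ab}}$.

For $w\in N^\N$ and $v\in M^\N$, put $C_w=\{a\in V:wa=0\}$ and $D_v=\{f\in V':fv=0\}$. Then $\stab(w,v)=G(C_w,D_v)$, $V/C_w\cong\langle w\rangle$ and $V'/D_v\cong\langle v\rangle$. Given $J\subset R$, we call an index $k$ {\it $J$-null} if $w_kx=0$ and $xv_k=0$ for all $x\in J$.

\begin{lemma}\label{LemModules}
Let $(w,v)$ be Haar distributed.

(1) The law of $C_w$ determines, and is determined by, the equivalence class of $N$.

(2) Almost surely, the entries of the elements of $C_w$ generate $I_N$.

(3) Almost surely, for every finite $J\subset I_N\cap I_M$ there are infinitely many $J$-null indices.

The analogues of (1) and (2) hold for $D_v$.
\end{lemma}

\begin{proof}
All columns of a matrix $X$ with $n$ rows lie in $C_w$ with probability $1/|N^nX|$. These events are closed under intersections and generate the Borel $\sigma$-algebra on the space of submodules, which proves (1). The same formula shows that if $a\in C_w$ with positive probability, then the entries of $a$ lie in $I_N$. Conversely, for $x\in I_N$ the independent events $e_kx\in C_w$ have probability $1/|Nx|>0$. This proves (2), and (3) follows in the same way.
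\end{proof}

\begin{example}\label{Ex}
(1) Take $R=\Z$ and $N=M=\Z/2$, and lift $w,v$ to integer sequences $\tilde w,\tilde v$. The first component of $\theta$ is $g\mapsto\frac12\tilde w(g-1)\tilde v \bmod 2$. Its kernel is an IRS of index two in the stabilizer that is not defined by the determinant.

(2) Take $R=\mathbb F_p[\varepsilon]/(\varepsilon^2)$ and $I=\varepsilon R$. The group $\GL(R,I)$ is abelian, and the kernel of a Haar-random homomorphism $\GL(R,I)\to\mathbb T$ is an ergodic IRS of level $I$. It almost surely does not contain $E(R,I)$, so Bass's lower bound fails for IRSs.
\end{example}

Finally, let $G=\bigcup_mG_m$ be a union of compact Lie groups, each a closed subgroup of the next. Here $\sub(G)$ consists of the subgroups $H$ for which every $H_m=H\cap G_m$ is closed. Its Borel structure is generated by the maps $H\mapsto H_m$, with the Hausdorff metric on the closed subgroups of $G_m$. We write $\g_m$ and $\h_m$ for the Lie algebras of $G_m$ and $H_m$.

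\section{Stabilizer Subgroups and Thick Subgroups}\label{SecThick}

We first isolate the one property of a random subgroup that the algebraic arguments use. Note that for $a\in V_{\le n}$ the map $f\mapsto1+af$ is a homomorphism on $V'_{>n}$.

\begin{definition}
A subgroup $H\le\GL(R)$ is {\it thick} if the following hold.
\begin{enumerate}
\item For every $a\in C(H)$ and all large $n$, the subgroup $\{f\in V'_{>n}:1+af\in H\}$ has finite index in $V'_{>n}$.
\item For every $f\in D(H)$ and all large $n$, the subgroup $\{a\in V_{>n}:1+af\in H\}$ has finite index in $V_{>n}$.
\end{enumerate}
\end{definition}

Conjugates of thick subgroups are thick.

\begin{lemma}\label{LemAverage}
If $\varphi$ is an IRS of $\GL(R)$, then $\varphi$-almost every subgroup is thick.
\end{lemma}

\begin{proof}
Fix $h\in\GL_n(R)$ and $b\in V_{\le n}$, and put $a=(h-1)b$. For $f$ in the abelian group $A=V'_{>n}$ let $u_f=1+bf$. Then
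\begin{equation}\label{EqComm}
hu_fh^{-1}u_f^{-1}=1+af.
\end{equation}
Let $\Omega=\{H:h\in H\}$, let $(F_j)$ be a F\o lner sequence in $A$, and consider the averages
$$\alpha_j(H)=\frac1{|F_j|}\sum_{f\in F_j}\mathbf 1_\Omega(u_f^{-1}Hu_f).$$
By the mean ergodic theorem, $\alpha_j$ converges in $L^2(\varphi)$ to the conditional expectation of $\mathbf 1_\Omega$ with respect to the $A$-invariant sets. This limit is positive almost everywhere on $\Omega$.

For $H\in\Omega$, equation \eqref{EqComm} gives $\alpha_j(H)=|F_j\cap A_H|/|F_j|$, where $A_H=\{f\in A:1+af\in H\}$. This ratio tends to zero if $A_H$ has infinite index. Hence $[A:A_H]<\infty$ for almost every $H\in\Omega$.

There are countably many triples $(n,h,b)$. The vectors $a$ with the property in (1) are closed under addition, and every element of $C(H)$ is a sum of vectors $(h-1)b$. This proves (1), and (2) is symmetric.
\end{proof}

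In the next three statements $H$ is a thick subgroup of level $I$, and $C=C(H)$, $D=D(H)$.

\begin{lemma}\label{LemNeutral}
Let $n,m\ge1$, and let $\mathcal A\subset C\cap V_{\le n}$, $\mathcal B\subset D\cap V'_{\le n}$ and $J\subset I$ be finite. There is $y\in\GL(R)$, acting only on the indices greater than $n$, such that $H^*=yHy^{-1}$ satisfies
$$1+ae_k'\in H^*,\qquad 1+e_kf\in H^*,\qquad e_kx\in C(H^*),\qquad xe_k'\in D(H^*)$$
for all $a\in\mathcal A$, $f\in\mathcal B$, $x\in J$ and $n<k\le n+m$. Moreover, $H^*\cap\GL_n(R)=H\cap\GL_n(R)$.
\end{lemma}

\begin{proof}
Consider the $x\in R$ for which $\{f\in V'_{>l}:xf\in D\}$ has finite index in $V'_{>l}$ for all large $l$. They form a two-sided ideal. This ideal contains every entry $a_i$ of every $a\in C$, because $1+af\in H$ implies $a_if\in D$. So it contains $I$. The symmetric statement holds for columns.

Consequently, there are $l\ge n$ and finite-index subgroups $P\le V_{>l}$ and $P'\le V'_{>l}$ such that
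$$1+ap'\in H,\qquad1+pf\in H,\qquad px\in C,\qquad xp'\in D$$
for all $p\in P$, $p'\in P'$, $a\in\mathcal A$, $f\in\mathcal B$ and $x\in J$.

On some infinite set of indices $i>l$, both cosets $e_i+P$ and $e_i'+P'$ are constant. Choose $m$ disjoint triples from this set. For a triple $(i,j,s)$ put
$$p=e_i-e_j\in P,\qquad p'=e_i'-e_s'\in P'.$$
Let $y_0^{-1}$ send $e_i,e_j,e_s$ to $p,\ e_j,\ e_i+e_s$ for each triple, and fix the other basis vectors. This matrix is invertible, $y_0p=e_i$, and $p'y_0^{-1}=e_i'$. Follow $y_0$ by a finitary permutation of the indices greater than $n$ that moves the first members of the triples to $n+1,\ldots,n+m$. The resulting $y$ has the required properties, and it commutes with $\GL_n(R)$.
\end{proof}

The next two proofs use the classical block identities of Whitehead and Vaserstein. The first is close in spirit to the results of Vavilov and Zhang \cite{VZ} on commutators of unrelativized elementary groups. We write $t_{ij}(X)$ for the block elementary matrix with $X$ in position $(i,j)$.

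\begin{proposition}\label{PropComm}
The subgroup $H$ contains the commutator subgroup of $G(C,D)$.
\end{proposition}

\begin{proof}
Let $p,q\in G(C,D)\cap\GL_n(R)$. We work in $\GL_{3n}(R)$ with blocks of size $n$, and write $g_{(i)}$ for $g$ placed in the $i$-th diagonal block. Let $\mathfrak c$ be the right ideal of $n\times n$ matrices with columns in $C$, let $\mathfrak d$ be the left ideal of those with rows in $D$, and let $\mathfrak i=M_n(I)$. Let $L$ be generated by
$$t_{12}(\mathfrak c),\quad t_{13}(\mathfrak c),\quad t_{21}(\mathfrak d),\quad t_{31}(\mathfrak d),\quad t_{23}(\mathfrak i),\quad t_{32}(\mathfrak i).$$
The group $L$ is normalized by $p_{(1)}$, $q_{(1)}$ and $p_{(2)}$. We claim that $[p,q]_{(1)}\in L$.

The map
\begin{equation}\label{EqZ}
z(X)=t_{21}(1)t_{12}(X)t_{21}(-1)=\begin{pmatrix}1-X&X\\-X&1+X\end{pmatrix}
\end{equation}
is a homomorphism in $X$. Put $X=p^{-1}-1$ and $Y=q-1$. Direct multiplication gives
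$$p_{(1)}p_{(2)}^{-1}=t_{12}(p-1)\,z(X)\,t_{21}(1-p).$$
So $z(X)$ normalizes $L$, and $p_{(1)}\equiv z(X)p_{(2)}$ modulo $L$. Since $q_{(1)}$ commutes with $p_{(2)}$, it suffices to show that it commutes with $z(X)$ modulo $L$. We have
$$q_{(1)}z(X)q_{(1)}^{-1}=t_{21}(q^{-1}-1)\,z(X)\,z(YX)\,t_{21}(1-q^{-1}),$$
and the outer factors lie in $L$. The column $\binom YY$ and the row $(-X,X)$ satisfy $(-X,X)\binom YY=0$. Therefore
$$z(YX)=1+\tbinom YY(-X,X)=\big[\,t_{13}(Y)t_{23}(Y),\ t_{31}(-X)t_{32}(X)\,\big]\in L.$$
This proves the claim.

Thus $[p,q]_{(1)}$ is a word in finitely many generators of $L$. Let $\mathcal A$, $\mathcal B$ and $J$ be the sets of columns, rows and entries, respectively, of the matrices from $\mathfrak c$, $\mathfrak d$ and $\mathfrak i$ that occur in this word. Lemma \ref{LemNeutral} with $m=n$ gives a conjugate $H^*$ containing the required generators $t_{12}$ and $t_{21}$. It also gives $e_kx\in C(H^*)$ and $xe_k'\in D(H^*)$ for $x\in J$ and $n<k\le2n$.

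Add these vectors to $\mathcal A$ and $\mathcal B$, and apply the lemma to $H^*$ with $2n$ in place of $n$. The new conjugate $H^{**}$ has the same intersection with $\GL_{2n}(R)$ as $H^*$, and it contains the required generators $t_{13},t_{31},t_{23},t_{32}$. Hence $[p,q]\in H^{**}\cap\GL_n(R)\subset H$.
\end{proof}

\begin{proposition}\label{PropKernel}
The subgroup $H$ contains the kernel of $\theta$ on $G(C,D)$.
\end{proposition}

\begin{proof}
Let $\Gamma=\GL(R,I)$ and $\Gamma'=[\Gamma,\Gamma]$. Suppose that $g\in\Gamma'$ and $g-1\in CD$. Write $g=1+AB\in\GL_n(R)$, where the $n\times m$ matrix $A$ has columns in $C$ and the $m\times n$ matrix $B$ has rows in $D$. Then $\gamma=1+BA$ is invertible, with inverse $1-Bg^{-1}A$, and
\begin{equation}\label{EqVas}
\begin{pmatrix}g&0\\0&\gamma^{-1}\end{pmatrix}=t_{12}(A)\,t_{21}(B)\,t_{12}(-A\gamma^{-1})\,t_{21}(-\gamma B).
\end{equation}
The four factors lie in $\Gamma$. Modulo $\Gamma'$ their product equals $t_{12}(A(1-\gamma^{-1}))\,t_{21}((1-\gamma)B)$. This element lies in $\Gamma'$, because both off-diagonal blocks have entries in $I^2$. As $g\in\Gamma'$ and $\Gamma'$ is normal in $\GL(R)$, we obtain $\gamma\in\Gamma'$.

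After padding $A$ and $B$ with zeros, we may assume that $\gamma$ is a product of commutators of elements $\gamma_1,\ldots,\gamma_r\in\Gamma\cap\GL_m(R)$. Apply Lemma \ref{LemNeutral} to the columns of $A$ and $-A\gamma^{-1}$, the rows of $B$ and $-\gamma B$, and the entries of the matrices $\gamma_s-1$. The conjugate $H^*$ contains the four factors in \eqref{EqVas}, and each $\mathrm{diag}(1_n,\gamma_s)$ lies in $G(C(H^*),D(H^*))$. Proposition \ref{PropComm}, applied to $H^*$, gives $\mathrm{diag}(1_n,\gamma)\in H^*$. Hence $g\in H^*\cap\GL_n(R)\subset H$.
\end{proof}

For Lie groups a fixed element may belong to $H$ with probability zero, so Lemma \ref{LemAverage} needs the following substitute.

\begin{lemma}\label{LemSard}
Let $\varphi$ be an IRS of a union $G=\bigcup_mG_m$ of compact Lie groups. For $\varphi$-almost every $H$, all $n<m$ and all $h\in H_n$,
$$(1-\Ad h)\,\g_m\subset\h_m+\g_n.$$
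\end{lemma}

\begin{proof}
Fix $n<m$. The closed subgroups of $G_m$ fall into countably many conjugacy classes \cite{Pa}. On each class, the law of $H_m$ is a multiple of the image of Haar measure. It therefore suffices to fix a closed $K\le G_m$ and to prove the inclusion for $H_m=yKy^{-1}$ and almost every $y\in G_m$.

Realize $G_m$ as a matrix group. Compact matrix groups are real algebraic, so
$$\{(k,y)\in K\times G_m:yky^{-1}\in G_n\}$$
is a real algebraic set. Hence it is a finite union of smooth submanifolds \cite[Section 2.9]{BCR}. By Sard's theorem, almost every $y$ is a regular value of the projection of each of them to $G_m$.

Take such a $y$, an element $h=yky^{-1}\in G_n$ with $k\in K$, and $\Xi\in\g_m$. There is a smooth curve $(k(t),y(t))$ in the above set which starts at $(k,y)$ and has $y'(0)=\Xi y$. Differentiating the curve $h(t)=y(t)k(t)y(t)^{-1}$ in $G_n$ gives
$$\g_n\ni h'(0)h^{-1}=(1-\Ad h)\Xi+(\Ad y)\big(k'(0)k^{-1}\big).$$
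The last term lies in the Lie algebra of $yKy^{-1}$.
\end{proof}

\section{Proofs of the main results}\label{SecProof}

We begin with the law of the pair $(C(H),D(H))$. Invariant random subgroups of a single free abelian group of infinite rank were classified by Bowen, Grigorchuk and Kravchenko \cite{BGK}, also through Pontryagin duality. For finite fields the two-sided statement corresponds to \cite[Theorem 1.3]{AL}.

\begin{proposition}\label{PropLaw}
Let $\varphi$ be an ergodic IRS of $\GL(R)$. There are compact modules $N,M$ and an ergodic invariant measure on $\sub(\GL(R))\times(N^\N\times M^\N)$, with marginals $\varphi$ and Haar measure, such that $C(H)=C_w$ and $D(H)=D_v$ almost surely.
\end{proposition}

\begin{proof}
The Pontryagin dual $\widehat R$ is a compact right module under $(\psi r)(x)=\psi(rx)$. Put $B=\widehat R^{\,\N}$. Given $H$, choose $\xi^1,\xi^2,\ldots$ independently according to Haar measure on the annihilator of $C(H)$ in $\widehat V$. Let $w_i\in B$ have coordinates $x\mapsto\xi^s(e_ix)$, $s\in\N$. Then $wa=0$ if and only if every $\xi^s$ is trivial on $aR$. The $\xi^s$ are almost surely dense in the annihilator, so $C_w=C(H)$. Construct $v$ from $D(H)$ symmetrically, with coordinates in a compact left module $B'$.

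The joint law of $(H,w,v)$ is invariant. Since $\varphi$ is ergodic, almost every ergodic component projects to $\varphi$ and satisfies $C(H)=C_w$, $D(H)=D_v$. Fix such a component.

The pairs $(w_i,v_i)$ are exchangeable. The limit $\nu$ of their empirical measures is $\GL(R)$-invariant, since each group element changes only finitely many pairs. So $\nu$ is constant, and by de Finetti's theorem the pairs are independent with law $\nu$. Let $\nu_1,\nu_2$ be its marginals.

Invariance under $e_{12}(r)$ shows that $(w_1,v_1+rv_2)$ and $(w_2-w_1r,v_2)$ both have law $\nu$. Let $\chi$ be a character of $B\times B'$ with $\widehat\nu(\chi)\ne0$. Taking Fourier coefficients, we find that
$$\chi(br,0)=\chi(0,rb')=1\quad\text{for all }r\in R,\ b\in\operatorname{supp}\nu_1,\ b'\in\operatorname{supp}\nu_2.$$
Let $N$ and $M$ be the closed submodules generated by these two supports. The measure $\nu$ is carried by $N\times M$, and $\widehat\nu$ vanishes at every character that is nontrivial on $N\times M$. Thus $\nu$ is Haar measure on $N\times M$.
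\end{proof}

\begin{proof}[Proof of Theorem \ref{ThMain}]
Take the measure given by Proposition \ref{PropLaw}. Lemma \ref{LemModules}(2) shows that $I_N=I_M=I$. Almost surely $S=G(C(H),D(H))$ contains $H$, and $H$ is thick by Lemma \ref{LemAverage}. Propositions \ref{PropComm} and \ref{PropKernel} now give (1) and (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThList}]
In both parts, a triple defines an equivariant image of an ergodic measure, and hence an ergodic IRS. We show that every ergodic IRS in question arises, and that it determines the triple.

(1) Over a regular ring all modules are flat and all ideals are idempotent, so $\theta(g)=[g]\in K_1(R,I)$. By Theorem \ref{ThMain}, $H=\theta^{-1}(\theta(H))$. The subgroup $\theta(H)$ does not change when $H$ is conjugated, so it is almost surely a constant $\Lambda$.

Conversely, start from a triple and let $H=\theta^{-1}(\Lambda)$. Let $a\in C_w$, and let $J$ be its set of entries. If $k$ is a $J$-null index outside the support of $a$, then $1+ae_k'\in S\cap E(R,I)\le H$. So $C(H)=C_w$, and likewise $D(H)=D_v$. By Lemma \ref{LemModules}(1), the IRS determines $N$ and $M$ up to equivalence.

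Next let $g\in\GL(R,I)$, and let $J$ be the set of entries of $g-1$. A copy of $g$ placed on $J$-null indices lies in $S$ and has class $[g]$. So $\theta$ is onto, and $\theta(H)=\Lambda$.

(2) The modules $N,M$ of Theorem \ref{ThMain} are finite, because $1\in I$. Almost surely $\langle w\rangle=N$ and $\langle v\rangle=M$, so $\theta=\theta_{w,v}$ takes values in the fixed countable group $\Tor(N,M)\oplus K_1(R)$. Naturality of Tor gives
$$\theta_{wy^{-1},\,yv}(ygy^{-1})=\theta_{w,v}(g).$$
Thus $\theta_{w,v}(H)$ is an invariant function of $(H,w,v)$. It is almost surely a constant $\Lambda$, and $H=\theta^{-1}(\Lambda)$.

Conversely, start from a triple and let $H=\theta^{-1}(\Lambda)$. There are infinitely many indices $k$ with $w_k=0$ and $v_k=0$, and for these $e_k\in C_w$ and $e_k'\in D_v$. If $a\in C_w$ and such a $k$ lies outside its support, then $1+ae_k'\in\ker\theta$. So $C(H)=C_w$, and likewise $D(H)=D_v$. In particular, the level is $R$.

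A copy of $g\in\GL_n(R)$ placed on such indices has image $(0,[g])$. For an $n\times n$ matrix $X\in C_wV'\cap VD_v$, form the matrix $z(-X)$ of \eqref{EqZ} with the second block on such indices. It lies in $S\cap E(R)$, and $z(-X)-1\equiv X$ modulo $C_wD_v$. So $\theta$ is onto. Hence, for almost every $H$, the triple $(V/C(H),V'/D(H),\theta(H))$ is isomorphic to $(N,M,\Lambda)$.
\end{proof}

\begin{corollary}
(1) If $R$ is infinite and simple, then every ergodic IRS of $\GL(R)$ is a Dirac measure.

(2) For every ergodic IRS $\varphi\ne\delta_{\{1\}}$ of $\GL(\Z)$ there is $l\ge1$ such that almost every $H$ contains $E(\Z,l\Z)$.
\end{corollary}

\begin{proof}
(1) The level is $0$ or $R$, and $R$ has no nonzero finite modules. Apply Theorem \ref{ThList}(2).

(2) The level $I$ is nonzero, so some positive $k\in I$ annihilates $N$ and $M$. Then $C_wD_v$ contains all finitely supported matrices with entries in $k^2\Z$. The commutator subgroup of $\GL(\Z,I)$ contains $E(\Z,k^2\Z)$. Hence $E(\Z,k^2\Z)\le\ker\theta\le H$.
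\end{proof}

\begin{proof}[Proof of Theorem \ref{ThLie}(1)]
Now let $V=\bigcup_n\K^n$, a right vector space with the standard inner product. For a subspace $W$, put $U(W)=\{g\in U:(g-1)V\subset W\}$, and let $\SU(W)$ be the kernel of the determinant on $U(W)$. For $a,b\in V$ write $a\wedge b=ab^*-ba^*$.

Let $H\ne\{1\}$ satisfy the conclusion of Lemma \ref{LemSard}. Put $C=\sum_{h\in H}(h-1)V$ and $\h=\bigcup_m\h_m$. If $h\in H_n$, $c\in\K^n$ and $b\in V_{>n}$, then
$$\big((1-h)c\big)\wedge b=(1-\Ad h)(c\wedge b)\in\h+\g_n.$$
So for every nonzero finite-dimensional $W\le C$ there is $n$ with $W\le\K^n$ and $W\wedge V_{>n}\subset\h+\g_n$. Since $W$ and $\g_n$ are finite-dimensional,
$$F=\{b\in V_{>n}:W\wedge b\subset\h\}$$
has finite real codimension in $V$. It is a $\K$-subspace, because $a\wedge(b\lambda)=(a\bar\lambda)\wedge b$.

Take any finite-dimensional $F_0\le F$ with $\dim F_0\ge5$. The Lie algebra of the connected group $\SU(W\oplus F_0)$ is simple. The real span $\p$ of $W\wedge F_0$ is the off-diagonal part of its symmetric decomposition, so $\p+[\p,\p]$ is a nonzero ideal. Therefore $\SU(W\oplus F_0)\le H$.

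It follows that $F\subset C$, so $C$ has finite codimension $k$. It also follows that $\SU(C)\le H\le U(C)$. Thus
\begin{equation}\label{EqLie}
H=\{g\in U(C):\det g\in\Lambda\},\qquad\Lambda=\det H.
\end{equation}
Put $C_m=C\cap\K^m$. As soon as $C_m\ne0$ we have $\Lambda=\det H_m$, so $\Lambda$ is closed. Both $k$ and $\Lambda$ are conjugation-invariant Borel functions of $H$. They are therefore constant for an ergodic IRS other than $\delta_{\{1\}}$.

It remains to show that exactly one IRS is carried by the subgroups \eqref{EqLie} with given $k$ and $\Lambda$; it is then automatically ergodic. The measure $\varphi_{k,\Lambda}$ is one such IRS, with $C=\{a:v_j^*a=0,\ j\le k\}$.

Let $\varphi$ be any such IRS, and let $\Omega_m$ be the event that $C_m$ has codimension $k$ in $\K^m$. This event is $U_m$-invariant, and $\varphi(\Omega_m)\to1$. Conditionally on $\Omega_m$, the subspace $C_m$ is uniformly distributed on the Grassmannian, as it is under $\varphi_{k,\Lambda}$ for $m\ge k$. So for $n\le m$ the laws of $C_n$ under the two measures differ by at most $1-\varphi(\Omega_m)$ on every event. Letting $m\to\infty$ shows that they agree. Since $C_n$ and $\Lambda$ determine $H_n$, we conclude that $\varphi=\varphi_{k,\Lambda}$.
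\end{proof}

\begin{proof}[Proof of Theorem \ref{ThLie}(2)]
Write $G=\bigcup_mG_m$. After passing to a subsequence, the $\g_m$ have rank at least $5$ and all belong to one of the series $\mathfrak{so}$, $\mathfrak{su}$, $\mathfrak{sp}$. Let $W_m$ be the natural complex $\g_m$-module.

Suppose that $G$ has an ergodic IRS that is not a Dirac measure. Then some proper noncentral subgroup $H$ satisfies the conclusion of Lemma \ref{LemSard}. Choose $n$ and $h\in H_n$ noncentral in $G_n$, and put $d=\dim G_n$. We first show that $h$ is almost scalar on $W_m$.

For large $m$ we have $\h_m\ne\g_m$, since otherwise $H=G$. Let $\p$ be the orthogonal complement of $\h_m$ in $\g_m$. Lemma \ref{LemSard} gives $\dim(1-\Ad h)\p\le d$. The group $G_m$ acts on $G_m/H_m$ by isometries with finite kernel, so $\dim\p\to\infty$. Hence, for large $m$, some nonzero $P\in\p$ is fixed by $\Ad h$.

The operators $\mathrm{ad}\,P$ and $1-\Ad h$ commute. Their product maps $\h_m$ into $(1-\Ad h)\p$, and it has rank at most $d$ on $\p$. Its rank on $\g_m$ is thus at most $2d$. Choose a maximal torus containing $h$ and $\exp(\mathbb RP)$. Then at most $2d$ roots are nontrivial on both $h$ and $P$.

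Lift $h$ to the simply connected cover, so that it acts on $W_m$. The weights of $W_m$ have multiplicity one. The difference of two weights $\epsilon\ne\pm\epsilon'$ is a root, and each root comes from at most two ordered pairs. So at most $4d$ such pairs are separated by both $h$ and $P$.

Split the weights into nonempty sets $A,A'$ on which $P$ takes disjoint sets of values. Choose $\epsilon\in A$ and $\epsilon'\in A'$, with the same value on $h$ if this is possible. There are $\dim W_m-1$ pairs in $(\{\epsilon\}\times A')\cup(A\times\{\epsilon'\})$. At most two of them consist of opposite weights, so at most $4d+2$ of them are separated by $h$. For large $m$, some pair in $A\times A'$ is therefore not separated by $h$. Hence $\epsilon$ and $\epsilon'$ take the same value $\lambda$ on $h$, and $h-\lambda$ has rank at most $4d+2$ on $W_m$.

Consequently, every element of $(1-\Ad h)\g_n\ne0$ has rank at most $8d+4$ on $W_m$. The elements of $\g_n$ whose rank on $W_m$ is bounded in $m$ form an ideal, so this holds for all of $\g_n$. Thus $\dim\g_nW_m$ is bounded, and only finitely many $\g_n$-modules occur as $\g_nW_m$. It follows that the Dynkin index of $\g_n\subset\g_m$ is bounded.

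The Dynkin index is a positive integer and is multiplicative \cite{Dy}. So $\g_m\subset\g_{m+1}$ has index one for all large $m$. This means that $W_{m+1}$ and $W_m$ have the same index as $\g_m$-modules. In rank at least $5$, the natural module and its dual have strictly smaller index than every other nontrivial irreducible module \cite{Dy}. Hence $W_{m+1}$ is the sum of a trivial module and $W_m$ or its dual.

The embeddings are therefore eventually standard up to automorphisms, and $G$ is a quotient of $\mathrm{Spin}(\infty)$, $\SU(\infty)$ or $\mathrm{Sp}(\infty)$ by a central subgroup. The first of these groups has center $\{\pm1\}$, and the other two have trivial center.
\end{proof}

\begin{remark}\label{RemSpecial}
Let $y\in\GL_n(R)$ and $m\ge n$. Conjugation by $y$ agrees on $\GL_m(R)$ with conjugation by $\mathrm{diag}(y,1_{m-n},y^{-1})\in E(R)$. So the IRSs of $E(R)$ are exactly the IRSs of $\GL(R)$ carried by subgroups of $E(R)$, and Theorems \ref{ThMain} and \ref{ThList} apply to them.

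In the same way, the ergodic IRSs of $\mathrm{SO}(\infty)$ and $\SU(\infty)$ are $\delta_{\{1\}}$ and the $\varphi_{k,\{1\}}$. A closed subgroup of $\mathrm{Spin}(\infty)$ whose image contains the rotation group of a three-dimensional subspace contains $-1$. Hence the ergodic IRSs of $\mathrm{Spin}(\infty)$ are $\delta_{\{1\}}$ and the preimages of those of $\mathrm{SO}(\infty)$.
\end{remark}

\end{document}
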